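\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}

\newcommand{\qed}{{\hspace*{\fill}\mbox{$\Box$}}\medskip}
\newcommand{\pf}{\noindent{\em Proof: }}
\newcommand{\cC}{{\cal C}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cM}{{\cal M}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fs}{{\mathfrak s}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\renewcommand{\thefootnote}{\fnsymbol{footnote}}
\footnotetext{Key words: Mixing time, colouring, spin system, phase
coexistence, conductance, reflection positivity, discrete torus.}
\footnotetext{Mathematics Subject Classifications: 05C15, 60J10, 82B20.}

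\title{Phase coexistence forces slow mixing\\ on the discrete torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider any nearest-neighbour system on $\Z^d$, $d\geq 4$, with
finitely many spin values and a symmetric interaction; hard
constraints are allowed. We show that if it has finitely many pure
phases, not all with the same spin densities on the two sublattices,
then every local Markov chain for the system on the torus of even side
$L$ needs $\exp\{\Omega(L^{d-1})\}$ steps to mix. The same holds for
$d=3$ if the interaction matrix has positive entries and is
invertible. We assume no small parameter, no correlation inequality
and no symmetry between the phases, and the exponent is best possible.
As a corollary we prove the conjecture of Galvin, Kahn, Randall and
Sorkin that local chains on proper $q$-colourings of high-dimensional
tori are this slow for every $q$. The proof combines a Gaussian
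domination inequality for reflections through vertices with an entropy
argument that makes interfaces flat.
\end{abstract}

\section{Introduction and statement of the results}

A standard way to sample a proper colouring, an independent set or a
configuration of some other spin system is to run a Markov chain that
changes a few spins at a time. On a lattice, such chains are believed
to be slow whenever the infinite system has several phases. To pass
from one phase to another the chain must drag an interface across the
box, and an interface ought to have a positive cost per unit area. In
this paper we turn that belief into a general theorem.

A {\em spin system} consists of a finite set $S$, a non-zero symmetric
matrix $W:S\times S\rightarrow[0,\infty)$, and activities
$\lambda_\cE,\lambda_\cO:S\rightarrow(0,\infty)$. On a bipartite graph
with classes $\cE$ and $\cO$ write $\lambda_x$ for $\lambda_\cE$ or
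$\lambda_\cO$ according to the class of $x$. A configuration $\sigma$
on a finite such graph has weight
$$
\wt(\sigma)=\prod_x\lambda_x(\sigma_x)\prod_{xy\in E}W(\sigma_x,\sigma_y).
$$
Proper $q$-colourings correspond to $S=\{0,\ldots,q-1\}$,
$W(a,b)={\bf 1}_{a\neq b}$ and unit activities. We call the system
{\em non-degenerate} if $W$ is invertible and all its entries are
positive. For example, the ferromagnetic and antiferromagnetic Potts
models are non-degenerate at every temperature in $(0,\infty)$.

For even $L$ let $Z_L$ be the total weight of the configurations on
the torus $\Z_L^d$, and let $\pi_L=\wt/Z_L$. A Markov chain $\cM$ on
the support of $\pi_L$ is {\em $\rho$-local} if no step changes more
than $\rho L^d$ spins. Its {\em mixing time} $\tau_\cM$ is the number
of steps needed, from the worst initial state, to come within $1/e$ of
stationarity in total variation. Glauber dynamics, which updates a
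single spin, is $\rho$-local for each $\rho>0$ once $L$ is large.

\medskip

Galvin \cite{Galvin} proved that local chains on $3$-colourings mix
slowly on the hypercube and on other bipartite graphs with good
expansion. For $3$-colourings of $\Z_L^d$ with $d$ large, Galvin and
Randall \cite{GR} and Galvin, Kahn, Randall and Sorkin \cite{GKRS}
obtained the lower bound $\exp\{L^{d-1}/(d^4\log^2L)\}$. The latter
authors conjectured a bound essentially exponential in $L^{d-1}$ for
every $q>3$ and $d\geq d(q)$ \cite[Conjecture 1.5]{GKRS}. Jenssen and
Keevash \cite{JK} proved slow mixing for general weighted
homomorphisms when $L$ is fixed and $d\rightarrow\infty$. Peled and
Spinka \cite{PS,PS2} classified the phases of $q$-colourings, and of
many other systems, on $\Z^d$ with $d$ large. As is pointed out in
\cite{GKRS}, however, phase coexistence does not by itself give a
mixing bound. (The implication for colourings is mentioned in passing
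in \cite{PR}, but we know of no earlier proof.)

The missing step is the cost of an interface. Earlier work bounds this
cost in one of two ways. The first needs a small parameter, and uses
contour or chessboard estimates tailored to the model
\cite{BCFKTVV,BCT,Galvin2,GKRS,HP}. The second works up to the
critical point, but needs correlation inequalities of Ising type
\cite{LP,GKPPS}. Biskup and Koteck\'y \cite{BK} showed that suitable
chessboard bounds restrict the possible phases. We go in the opposite
direction, from the list of phases to the cost of an interface.

\medskip

To state the result we need some definitions. A probability measure
$\nu$ on $S^{\Z^d}$ is {\em $k$-periodic} if it is invariant under
translation by $(k\Z)^d$, and {\em periodic} if this holds for some
$k$. Its {\em free energy} is
$$
F(\nu)=\lim_{n\rightarrow\infty}n^{-d}
\bigl(H(\nu_n)+\nu_n(\log\wt)\bigr),
$$
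where $\nu_n$ is the marginal on $[0,n)^d$, $H$ is entropy, and
logarithms are natural. Let $p$ be the maximum of $F$. An {\em
equilibrium state} is a periodic measure with $F=p$; for colourings,
this is a measure of maximal entropy. A {\em pure phase} is a
$2$-periodic equilibrium state that is ergodic under $(2\Z)^d$.

An {\em order parameter} $f$ is a pair of functions
$f_\cE,f_\cO:S\rightarrow\R$. Write $f_x$ for $f_\cE(\sigma_x)$ or
$f_\cO(\sigma_x)$ according to the class of $x$. Let $m(\mu)$ be the
average of $\mu(f_x)$ over $x\in\{0,1\}^d$, and set
$$
X=X(f)=\{m(\mu):\mu\mbox{ a pure phase}\}.
$$

\begin{thm}\label{thm-main}
Consider a spin system on $\Z^d$, where either $d\geq4$, or $d=3$ and
the system is non-degenerate. Suppose that $2\leq|X(f)|<\infty$ for
some order parameter $f$. Then there are $\rho,c>0$ such that for all
large even $L$, every ergodic $\rho$-local Markov chain $\cM$ with
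stationary distribution $\pi_L$ satisfies
$$
\tau_\cM\geq\exp\{cL^{d-1}\}.
$$
\end{thm}

The hypothesis holds whenever there are finitely many pure phases and
two of them differ in the density of some spin on $\cE$ or on $\cO$.
So the theorem covers both broken symmetries and first-order
transitions between unrelated phases, however close to a critical
point. The exponent cannot be improved: if $W$ has positive entries
then a canonical path argument shows that Glauber dynamics mixes in
time $\exp\{O(L^{d-1})\}$ (see {\em e.g.} \cite{Martinelli}).

\begin{remark}
The constants come from a compactness argument and are not explicit.
We do not treat $d=2$, nor systems with hard constraints when $d=3$.
\end{remark}

Any classification of phases can now be converted into a mixing bound.
For colourings we obtain the conjecture of \cite{GKRS}, with an
explicit $\rho$. For $q=3$ the result removes the factor $\log^2L$
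from the bound of \cite{GR,GKRS} and raises $\rho$ from about $.22$ to
$1/3$.

\begin{cor}\label{cor-col}
There is an absolute constant $C$ with the following property. If
$q\geq3$ and $d\geq Cq^{10}\log^2q$, then there is $c>0$ such that for
all large even $L$, every ergodic $(1/q)$-local chain on the proper
$q$-colourings of $\Z_L^d$ with uniform stationary distribution has
mixing time at least $\exp\{cL^{d-1}\}$.
\end{cor}

More generally, suppose $\lambda_\cE=\lambda_\cO=\lambda$. A {\em
pattern} is an ordered pair $(A,B)$ of subsets of $S$ such that $W$
takes its maximum value throughout $A\times B$. It is {\em dominant}
if it maximizes $\lambda(A)\lambda(B)$. Two patterns are {\em
equivalent} if some permutation of $S$ preserving $\lambda$ and $W$
takes one to the other as an unordered pair.

\begin{cor}\label{cor-gen}
If there are at least two dominant patterns, and all of them are
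equivalent, then the conclusion of Theorem \ref{thm-main} holds for
all sufficiently large $d$.
\end{cor}

As in \cite{Galvin}, we use the conductance bound of Dyer, Frieze and
Jerrum \cite{DFJ}. If $A$ and $B$ are disjoint, $\pi_L(A)\leq1/2$, and
every step from $A$ ends in $A\cup B$, then
\begin{equation}\label{conductance}
\tau_\cM\geq\frac{\pi_L(A)}{8\pi_L(B)}.
\end{equation}
Let $M=L^{-d}\sum_xf_x$. The source of our bottlenecks is the
following large deviation bound. Theorem \ref{thm-main} will come from
a refinement of it, Proposition \ref{prop-majority}.

\begin{thm}\label{thm-main2}
Suppose that either
\begin{enumerate}
\item[(i)] $d\geq4$ and $X$ is finite, or
\item[(ii)] $d\geq3$ and the system is non-degenerate.
\end{enumerate}
For every compact interval $I$ disjoint from the closure of $X$ there
is $c>0$ such that $\pi_L(M\in I)\leq\exp\{-cL^{d-1}\}$ for all large
even $L$.
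\end{thm}

\noindent{\em Proof of Corollary \ref{cor-col}: }Peled and Spinka
\cite[Theorems 1.1--1.3]{PS} prove the following. For each ordered
partition $(A,B)$ of the colours into sets of sizes $\lfloor
q/2\rfloor$ and $\lceil q/2\rceil$, in either order, the measures with
$(A,B)$ boundary conditions converge to a $2$-periodic extremal Gibbs
measure $\mu_{A,B}$ of maximal entropy. Every periodic Gibbs measure
of maximal entropy is a mixture of these. Under $\mu_{A,B}$ an even
vertex is coloured outside $A$, or an odd vertex outside $B$, with
probability at most $\eps=\exp\{-d/(q^3(q+\log d))\}$.

Equilibrium states are Gibbs measures \cite[Chapter 4]{Ruelle}, so the
$\mu_{A,B}$ are exactly the pure phases. Take
$f_\cE=-f_\cO=2\cdot{\bf 1}_{\{0\}}$. Then $M$ is the proportion of
$\cE$ coloured $0$ minus the proportion of $\cO$ coloured $0$. By the
symmetry among the colours of $A$, and among those of $B$,
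$$
|m(\mu_{A,B})|\geq\frac{1-\eps}{\lceil q/2\rceil}-\eps>\frac1q
$$
if $C$ is large. Theorem \ref{thm-main2} gives $\pi_L(|M|\leq1/q)\leq
\exp\{-cL^{d-1}\}$. The events $\{M>1/q\}$ and $\{M<-1/q\}$ are
equally likely, and one step changes $M$ by at most $2/q$. Now apply
(\ref{conductance}). \qed

\noindent{\em Proof of Corollary \ref{cor-gen}: }By \cite{PS2} (see
\cite[Theorem 1.4]{PS}), for large $d$ there is exactly one pure phase
$\mu_{A,B}$ for each dominant pattern. It gives an even vertex a spin
in $A$, and an odd vertex a spin in $B$, with probability $1-o(1)$ as
$d\rightarrow\infty$. If two distinct phases $\mu_{A,B}$ and
$\mu_{A',B'}$ had the same spin densities, then subadditivity of
entropy would give
$$
p\leq d\log\max W+\tfrac12\log\bigl(\lambda(A\cap A')\lambda(B\cap B')\bigr)+o(1).
$$
For large $d$ this is impossible, since a product measure supported on
$(A,B)$ achieves $d\log\max W+\frac12\log(\lambda(A)\lambda(B))$. So
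Theorem \ref{thm-main} applies. \qed

\section{Proofs of Theorems \ref{thm-main} and \ref{thm-main2}}

\subsection{Overview of the proof}

Call a block of side $K$ bad if the average of $f$ over it is far from
$X$. By the chessboard estimate and a Peierls argument, it is enough
to show that making every block bad lowers the free energy by much
more than $K^{-d}$ per vertex. There are two ways to make blocks bad.
One is to keep the system out of equilibrium on a bounded scale, and
this has a constant cost per vertex. The other is to put different
phases in different parts of each block. The variational principle
gives no useful bound on the cost of this. Our main lemma shows that
it is at least of order $K^{-2}$.

For non-degenerate systems the main lemma follows from a sub-Gaussian
bound on gradients of local functions. The Gaussian domination of
Fr\"ohlich, Simon and Spencer \cite{FSS} uses reflections between
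vertices, and needs a ferromagnetic interaction. We reflect through
vertices instead. Because the transfer matrix can be inverted locally,
a gradient acts to first order as an antisymmetric matrix, and such a
perturbation changes norms only at second order.

With hard constraints this inversion is unavailable. We use the
chessboard estimate to reduce to external fields that depend only on
the last coordinate, and then regard each column as a single spin in
dimension $d-1$. When $d-1\geq3$, every spin system has an equilibrium
state that obeys the ergodic theorem at a rate {\em independent of the
system}. In such a state interfaces are flat. Between two phases there
is then a slab of bounded width on which $f$ has a deterministic
average outside $X$. If this slab cost nothing, then by reflecting it
repeatedly we would build a pure phase with that average. So it has a
positive cost.

\subsection{The proof, assuming the main lemma}

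By scaling we assume $|f_x|\leq1$. Let $g_x$ be the average of $f$
over $x+\{0,1\}^d$, and let $Y^K_x$ be the average of $g$ over
$x+[0,K)^d$. Then $Y^K_x$ is a function of the {\em block}
$x+[0,K]^d$, and reflection in a face of the block takes it to the
corresponding function of the adjacent block. The average of $Y^K_x$
over the torus is $M$, and
\begin{equation}\label{lipschitz}
|Y^K_x-Y^K_y|\leq2\|x-y\|_1/K.
\end{equation}
Set $V_{r,K}=L^{-d}\sum_x|Y^r_x-Y^K_x|$.

\begin{lemma}[main lemma]\label{lem-main}
Assume (i) or (ii). For each $\eps>0$ there are an even $r$ and $c>0$
such that for all large multiples $K$ of $r$, and then all large
multiples $L$ of $2K$,
$$
\pi_L(V_{r,K}>\eps)\leq\exp\{-cL^d/K^2\}.
$$
\end{lemma}

We prove this in Sections \ref{sec-soft} and \ref{sec-hard}. To deduce
the theorems we need three general tools.

We use the following standard facts freely (see \cite[Chapter
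3]{Ruelle}). The functional $F$ is affine, invariant under translation
by $(2\Z)^d$, and upper semicontinuous on the measures of any given
period. Hence pure phases exist, and the average of an equilibrium
state over its translates by $(2\Z)^d$ is a mixture of pure phases.
For a function $h$ of finitely many spins (a {\em local} function) and
$x\in(2\Z)^d$, write $h_x$ for the translate of $h$ by $x$.

\begin{lemma}\label{lem-torus}
For every spin system the following hold, with $L$ even.
\begin{enumerate}
\item[(a)] $\log Z_L\leq pL^d+dL^{d-1}\log|S|$.
\item[(b)] Let $\mu$ be an equilibrium state. There is a constant $C$
and, for each $L$, a measure $\mu_L$ on the torus under which each of
the $2^d$ reflected copies of $[0,L/2]^d$ has the (reflected) law
$\mu$, such that for every function $\Phi$
\begin{equation}\label{variational}
\mu_L(\Phi)\leq\log\pi_L(e^\Phi)+CL^{d-1}.
\end{equation}
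Moreover $\log Z_L\geq pL^d-CL^{d-1}$.
\item[(c)] Let $h$ be local, and let $a$ exceed the supremum of
$\mu(h)$ over pure phases $\mu$. The $\pi_L$-probability that the
average of the $h_x$ is at least $a$ is $\exp\{-\Omega(L^d)\}$.
\end{enumerate}
\end{lemma}

\pf (a) Condition $\pi_L$ on the most likely values of the spins on
$\bigcup_i\{x_i=0\}$. Tiling $\Z^d$ with independent copies of the
result gives a periodic measure with $L^dF\geq\log
Z_L-dL^{d-1}\log|S|$.

(b) Sample the boundary of $[0,L/2]^d$ from $\mu$, and extend it by
reflection. Fill in the $2^d$ boxes independently with the conditional
law given that boundary. Subadditivity of entropy gives
$$
H(\mu_L)+\mu_L(\log\wt)\geq pL^d-O(L^{d-1}).
$$
Jensen's inequality gives
$H(\mu_L)+\mu_L(\log\wt+\Phi)\leq\log(Z_L\pi_L(e^\Phi))$. Together
with (a), these imply both claims.

(c) Otherwise the probability is $\exp\{-o(L^d)\}$ along a
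subsequence. For $\pi_L$ conditioned on the event, entropy plus
expected log-weight is then at least $pL^d-o(L^d)$. By subadditivity
of entropy, any weak limit point is a $2$-periodic equilibrium state.
In it $h$ has mean at least $a$, a contradiction. \qed

Next we set up transfer matrices. Cut a torus with even sides into
layers $\{x_1=j\}$. Let $D_j$ be the diagonal matrix of the weights of
the configurations on layer $j$, and let $W^\otimes$ be the tensor
product of one copy of $W$ for each vertex of a layer. Put
$$
T_j=D_j^{1/2}W^\otimes D_{j+1}^{1/2}.
$$
These matrices are alternately $T=T_0$ and $T^\top$. If there are $L$
layers then the total weight is $\Tr(TT^\top)^{L/2}=\|T\|_L^L$. Here
$\|\cdot\|_n$ is the Schatten norm, and $\|\cdot\|$ will be the
operator norm.

The case $L'=L$ of the next lemma is the chessboard estimate of
\cite{FILS}.

\begin{lemma}\label{lem-chess}
Let $L\geq2K$ be even, let $L'$ be the largest multiple of $2K$ not
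exceeding $L$, and let $n=L'/K$. For $u\in(K\Z)^d\cap[0,L')^d$ let
$\psi_u\geq0$ be a function of the block $u+[0,K]^d$. Let $\Psi_u$ be
the product of the $n^d$ copies of $\psi_u$ on $\Z_{L'}^d$ obtained by
repeated reflection in the faces of blocks. Then
$$
\pi_L\Bigl(\prod_u\psi_u\Bigr)\leq|S|^{d(L-L')L^{d-2}}
\prod_u\pi_{L'}(\Psi_u)^{1/n^d}.
$$
\end{lemma}

\pf Put $\ell=L-L'$. Let $A_j$ be the transfer matrix from layer $jK$
to layer $(j+1)K$, with the functions $\psi_u$ of that slab inserted.
H\"older's inequality for Schatten norms gives
$$
Z_L\pi_L\Bigl(\prod\psi_u\Bigr)
=\Tr\bigl(A_0\cdots A_{n-1}(TT^\top)^{\ell/2}\bigr)
\leq\|T\|^\ell\prod_j\bigl(\Tr(A_jA_j^\top)^{n/2}\bigr)^{1/n}.
$$
The $j$th trace is the weighted sum on a torus whose first side is
$L'$, with the functions of slab $j$ reflected into every slab.
Repeating this in each direction gives the bound
$$
Z_{L'}\prod_{i=1}^d\|T^{(i)}\|^\ell\prod_u\pi_{L'}(\Psi_u)^{1/n^d},
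$$
where $T^{(i)}$ is the transfer matrix used at step $i$. Each
$T^{(i)}$ has at most $|S|^{L^{d-1}}$ singular values, so
$$
\|T^{(i)}\|^\ell\,\|T^{(i)}\|_{L'}^{L'}\leq
|S|^{\ell L^{d-2}}\|T^{(i)}\|_L^L.
$$
Applying this for $i=d,\ldots,1$ restores the sides to length $L$ one
at a time. \qed

The third tool is a Peierls bound of the type proved in \cite{DP}.

\begin{lemma}\label{lem-peierls}
Let $d\geq3$, $0<\theta<1/2$ and $\delta\leq100^{-d}\theta$. Let $B$
be a random subset of the grid $\Lambda=[0,n)^d$ with ${\mathbb
P}(A\subseteq B)\leq\Xi\delta^{|A|}$ for all $A$. Put
$\ell=\theta^{1/d}n$. With probability at least
$1-\Xi\exp\{-\ell^{d-1}/(10d^2)\}$, some component of
$\Lambda\setminus B$ has at least $(1-\theta)n^d$ vertices.
\end{lemma}

\pf Say that a set is $*$-connected if it is connected under
$\ell^\infty$-adjacency. Let $C_1,C_2,\ldots$ be the $*$-components
of $B$. We use two facts about $\Lambda$. If a set separates two
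vertices then so does a $*$-connected subset of it \cite[Lemma
2]{Timar}. A set of $s\leq n^d/2$ vertices has at least $s^{1-1/d}$
boundary edges \cite{BL}.

By the second fact, $C_i$ together with the components of
$\Lambda\setminus C_i$ of size at most $n^d/2$ has at most
$5d^2|C_i|^{d/(d-1)}$ vertices. By the first, the vertices outside all
these sets lie in one component of $\Lambda\setminus B$. So if the
conclusion fails then $\sum|C_i|^{d/(d-1)}\geq\ell^d/(5d^2)$. With
$\varphi(s)=\min\{s,s^{d/(d-1)}/\ell\}$ this implies
$$
\sum\varphi(|C_i|)\geq\ell^{d-1}/(5d^2),
$$
whether or not some $|C_i|$ exceeds $\ell^{d-1}$.

There are at most $n^d(e3^d)^s$ sets of size $s$ that are
$*$-connected, and $e^{\varphi(s)}-1\leq s^2e^s/\ell$. Expanding
$\prod_i(1+(e^{\varphi(|C_i|)}-1))$ therefore gives
$$
{\mathbb E}\,e^{\sum\varphi(|C_i|)}
\leq\Xi\exp\Bigl\{\frac{n^d}{\ell}\sum_{s\geq1}s^2(e^23^d\delta)^s\Bigr\}
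\leq\Xi\exp\Bigl\{\frac{\ell^{d-1}}{10d^2}\Bigr\},
$$
where we use $n^d/\ell=\ell^{d-1}/\theta$. Markov's inequality
completes the proof. \qed

Phases that are not related by a symmetry may have very different
weights on the torus. To balance them we allow a field of order $1/L$;
shifting a parameter in this way is familiar from finite-size scaling
\cite{BoK}. Let $\pi_L^s$ be the probability measure proportional to
$\exp\{sL^{d-1}M\}\pi_L$.

\begin{prop}\label{prop-majority}
Assume (i) or (ii), and let $I$ be as in Theorem \ref{thm-main2}.
There are arbitrarily large $K$ for which the following holds, with
$\theta=K^{-d^2}$. Fix $s_0$, let $L$ be even and large, and let
$|s|\leq s_0$. Then, with $\pi_L^s$-probability at least
$$
1-\exp\{-\theta KL^{d-1}/(10d^2)\},
$$
one of the two components of $\R\setminus I$ contains $Y^K_x$ for all
but at most $2\theta L^d$ vertices $x$.
\end{prop}

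\pf Let $\gamma=\min\{1,\dist(I,X)/2\}$, and call $u$ {\em bad} if
$\dist(Y^K_u,X)\geq\gamma$. Put $\gamma'=(\gamma/2)(\gamma/4d)^d$ and
$\eps=\gamma'/(2^d+3)$, and take $r$ from Lemma \ref{lem-main}. We
first claim that, for $K$ and $L$ as in that lemma,
\begin{equation}\label{allbad}
\pi_L(\mbox{every $u\in(K\Z)^d$ is bad})\leq\exp\{-c_1L^d/K^2\},
\end{equation}
with $c_1>0$ independent of $K$.

Let $\mu$ be a pure phase. Apply (\ref{variational}) with
$\Phi=(cL^d/K^2){\bf 1}\{V_{r,K}>\eps\}$. By Lemma \ref{lem-main} this
gives $\mu_L(V_{r,K}>\eps)\rightarrow0$. Keeping only the terms of
$V_{r,K}$ supported in $[0,L/2]^d$, we see that the average of
$\mu(|Y^r_x-Y^K_x|)$ over $x\in\{0,1\}^d$ is at most $2^d\eps$. Let
$K\rightarrow\infty$. By the ergodic theorem, the average of
$\mu(\dist(Y^r_x,X))$ is at most $2^d\eps$.

This holds for every pure phase. By Lemma \ref{lem-torus}(c), the
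average of $\dist(Y^r_x,X)$ over the torus is less than $(2^d+1)\eps$,
except with probability $\exp\{-\Omega(L^d)\}$. On the event in
(\ref{allbad}), however, (\ref{lipschitz}) shows that the average of
$\dist(Y^K_x,X)$ is at least $\gamma'$. These two bounds together
force $V_{r,K}>\eps$, and (\ref{allbad}) follows.

Now fix an integer $J\geq2d/\gamma$ and a large multiple $K$ of $2Jr$.
Let $L$ be any large even number, with $L'$ as in Lemma
\ref{lem-chess}. Consider the grid
$\Lambda=((K/J)\Z)^d\cap[0,L')^d$. Any $A\subseteq\Lambda$ has at
least $|A|/J^d$ points in one coset of $(K\Z)^d$. The measure
$\pi_L^s$ belongs to the spin system with activities
$\lambda_xe^{sf_x/L}$, and this change of activities multiplies
probabilities on $\Z_{L'}^d$ by at most $\exp\{2s_0L^{d-1}\}$. So
Lemma \ref{lem-chess} and (\ref{allbad}) give
$$
\pi^s_L(\mbox{every $u\in A$ is bad})\leq e^{O(L^{d-2})}\delta^{|A|},
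\qquad\delta=\exp\{-c_1K^{d-2}/(2J^d)\}.
$$
Since $d\geq3$, we have $\delta\leq100^{-d}\theta$ for large $K$.
Apply Lemma \ref{lem-peierls} with $n=JL'/K\geq2L/K$, so that
$\ell^{d-1}\geq2\theta KL^{d-1}$. With the stated probability, there
is a connected set of points that are not bad covering all but a
proportion $\theta$ of $\Lambda$.

At each point $u$ of this set, $\dist(Y^K_u,I)>\gamma$. By
(\ref{lipschitz}) these values all lie on the same side of $I$, and so
do the values $Y^K_x$ for $x\in u+[0,K/J)^d$. This accounts for at
least $(1-\theta)(L')^d\geq(1-2\theta)L^d$ vertices. \qed

\noindent{\em Proof of Theorem \ref{thm-main2}: }Apply Proposition
\ref{prop-majority} to a slightly larger interval, with $K$ large, and
recall that $M$ is the average of the numbers $Y^K_x\in[-1,1]$. \qed

\noindent{\em Proof of Theorem \ref{thm-main}: }Consider the event
that $M$ is above the midpoint of the two largest elements of $X$, and
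the event that it is below the midpoint of the two smallest. They are
disjoint. Since we may run the argument for both $f$ and $-f$, it
suffices to treat those $L$ for which the first has probability at
most $1/2$. After shifting and scaling $f$ we have, for some $a>0$,
$$
|f_x|\leq1,\qquad\max X=2a,\qquad\max(X\setminus\{2a\})=-2a,\qquad
\pi_L(M>0)\leq1/2.
$$

For a pure phase $\mu$ we have $\mu_L(M)=m(\mu)$, so
(\ref{variational}) gives
$$
\log\pi_L(e^{sL^{d-1}M})\geq(s\,m(\mu)-C)L^{d-1}.
$$
Use this with $m(\mu)=\pm2a$. It shows that for some constant $s_0>0$,
both $\pi_L^{s_0}(M\leq0)$ and $\pi_L^{-s_0}(M>0)$ tend to $0$. By
continuity we may choose $s=s(L)\in[-s_0,s_0]$ with
$\pi^s_L(M>0)=1/2$.

Take a large $K\geq300d^2s_0$ from Proposition \ref{prop-majority},
with $I=[-a,a]$. Let $\chi(y)$ be $1$ for $y\leq-a$, $0$ for $y\geq
a$, and linear in between. Set
$$
N=L^{-d}\sum_x\chi(Y^K_x),\qquad A=\{N\leq2\theta\},\qquad
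B=\{2\theta<N\leq3\theta\}.
$$
Changing one spin changes $N$ by at most $1/(aL^d)$. So with
$\rho=a\theta$, every step from $A$ ends in $A\cup B$. Since
$a-y\leq2\chi(y)$ on $[-1,1]$, we have $M\geq a-2N$. Hence
$A\subseteq\{M>0\}$ and $\pi_L(A)\leq1/2$. On the event in Proposition
\ref{prop-majority}, either $A$ occurs, or $N\geq1-2\theta$ and $M<0$.
Therefore
\begin{equation}\label{tilted}
\pi_L^s(A)\geq1/2-o(1),\qquad\pi_L^s(B)\leq\exp\{-30s_0\theta L^{d-1}\}.
\end{equation}

It remains to remove the field. For a pure phase $\mu$ let $N(\mu)$ be
the average of $\mu(\chi(Y^K_x))$ over $x\in\{0,1\}^d$. Either
$m(\mu)=2a$, or $m(\mu)<0$ and
$2a-m(\mu)\leq2(a-m(\mu))\leq4N(\mu)$. In both cases $0\leq
2a-m(\mu)\leq4N(\mu)$. Two applications of Lemma \ref{lem-torus}(c)
show that
$$
|M-2a|\leq4N+\theta
$$
outside an event $G$ with $\pi_L(G)=\exp\{-\Omega(L^d)\}$. In
particular $|M-2a|\leq13\theta$ on $(A\cup B)\setminus G$. The density
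of $\pi_L^s$ with respect to $\pi_L$ is everywhere
$\exp\{O(L^{d-1})\}$, so (\ref{tilted}) gives
\begin{eqnarray*}
\frac{\pi_L(B)}{\pi_L(A)}&\leq&e^{26s_0\theta L^{d-1}}
\frac{\pi^s_L(B)}{\pi^s_L(A\setminus G)}+\frac{\pi_L(G)}{\pi_L(A)}\\
&\leq&3e^{-4s_0\theta L^{d-1}}+e^{-\Omega(L^d)}.
\end{eqnarray*}
The theorem follows from (\ref{conductance}). \qed

\subsection{The main lemma for non-degenerate systems}\label{sec-soft}

Here is the Gaussian domination inequality.

\begin{lemma}\label{lem-gauss}
For every non-degenerate system and every local function $h$ there is
$\kappa$ such that for all large even $L$ and all real $t_{x,i}$,
$$
\pi_L\Bigl(\exp\sum_{x,i}t_{x,i}(h_{x+2e_i}-h_x)\Bigr)
\leq\exp\Bigl\{\kappa\sum_{x,i}t_{x,i}^2\Bigr\}.
$$
Here $x$ runs over $(2\Z_L)^d$ and $1\leq i\leq d$.
\end{lemma}

\pf By H\"older's inequality we may split the exponent into a bounded
number of parts and treat each separately. So take $i=1$.

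Choose a layer to the left of the support of $h$, and let $h^*$ be the
reflection of $h$ in it. Then $h^*$ is also the reflection of
$h_{2e_1}$ in the next layer, and
$$
h_{2e_1}-h=(h_{2e_1}-h^*)-(h-h^*).
$$
It is therefore enough to treat sums $\sum_xt_x(h_x-h^*_x)$, where
(after relabelling the layers) $h$ depends on layers $0,\ldots,r$ and
$h^*$ is its reflection in layer $0$. Splitting again, we may assume
that in each coordinate any two of the points $x$ either agree or
differ by more than a large constant.

Matrices indexed by layer configurations act on $\bigotimes_{y\in
\Z_L^{d-1}}\R^S$. Say that such a matrix is {\em supported} on $U$ if
it acts as the identity on the factors outside $U$. Conjugation by
$D_j^{1/2}$ enlarges the support by distance at most $1$, and
conjugation by $W^\otimes$ does not enlarge it. In both cases the
factors that do not meet the support cancel. So the norm grows by a
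factor that is bounded in terms of $|U|$, independently of $L$. This
is where non-degeneracy is used.

Put $Q_j=T_0\cdots T_{j-1}$ and $Q=Q_r$. For a function $\psi$ of
layers $0,\ldots,r$, let $Q[\psi]$ be the product $Q$ with $\psi$
inserted, that is,
$$
Q[\psi](\xi_0,\xi_r)=\sum_{\xi_1,\ldots,\xi_{r-1}}
\psi(\xi_0,\ldots,\xi_r)\prod_{j<r}T_j(\xi_j,\xi_{j+1}).
$$
Set $R[\psi]=Q[\psi]Q^{-1}$. If $\psi=\prod_j\psi_j(\xi_j)$ then,
regarding each $\psi_j$ as a diagonal matrix,
$$
R[\psi]=\psi_0\,(Q_1\psi_1Q_1^{-1})\cdots(Q_r\psi_rQ_r^{-1}).
$$
By linearity we obtain the following for any $\psi$ that depends only
on $[0,r]\times U$. The matrix $R[\psi]$ is supported within distance
$2r$ of $U$, and $\|R[\psi]\|\leq C\|\psi\|_\infty$ with $C$
independent of $L$. Also $R[\psi\psi']=R[\psi]R[\psi']$ whenever the
corresponding sets $U$ and $U'$ are more than $4r$ apart.

The product $T_{-r}\cdots T_{r-1}$ equals $Q^\top Q$. Inserting
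$\exp\{t(h-h^*)\}$ changes it to $Q^\top E(t)Q$, where
$$
E(t)=R[e^{-th}]^\top R[e^{th}]={\rm Id}+t\bigl(R[h]-R[h]^\top\bigr)+O(t^2)
$$
for $|t|\leq1$. A real antisymmetric matrix $A$ satisfies $\|{\rm
Id}+tA\|^2=1+t^2\|A\|^2$. Hence
$$
\|E(t)\|\leq e^{\kappa t^2}
$$
for $|t|\leq1$ and a suitable $\kappa$. For $|t|>1$ the same bound
follows from $\|E(t)\|\leq C^2\exp\{2|t|\|h\|_\infty\}$.

Now insert all the terms. Terms with different $x_1$ use disjoint sets
of layers. Terms with the same $x_1$ contribute a product of
translates of the matrices $E(t_x)$, with disjoint supports. So the
weighted sum is the trace of $T_0\cdots T_{L-1}$ with these matrices
placed between the factors. By H\"older's inequality it is at most
$\|T\|_L^L\prod_x\|E(t_x)\|\leq Z_L\exp\{\kappa\sum t_x^2\}$. \qed

\noindent{\em Proof of Lemma \ref{lem-main} under (ii): }Put $n=L/2$
and fix $z\in\{0,1\}^d$. Let $U_x=Y^2_{z+2x}$ for $x\in\Z_n^d$. For
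even $r\leq K$ we have
$$
Y^r_{z+2x}-Y^K_{z+2x}=(AU)_x,
$$
where $A$ is the difference of the operators that average over boxes
of sides $r/2$ and $K/2$. Let $G$ be the inverse of the Laplacian of
$\Z_n^d$ on functions of sum zero. For such a function $a$, Lemma
\ref{lem-gauss} with $t=\nabla Ga$ gives $\pi_L(e^{\langle
a,U\rangle})\leq e^{\kappa\langle a,Ga\rangle}$.

Let $B=AGA^\top$. Its eigenvalue at a frequency
$k\in[-\pi,\pi]^d\setminus\{0\}$ is at most $C|\hat A(k)|^2/|k|^2$.
Here and below $C$ depends only on $d$. Since $|\hat A(k)|\leq CK|k|$,
we have $\|B\|\leq CK^2$. Since $|\hat A|\leq2$ and $\int|\hat
A|^2\leq Cr^{-d}$, splitting the integral at $|k|=1/r$ gives
$$
\limsup_{n\rightarrow\infty}n^{-d}\Tr B\leq
C\int\frac{|\hat A(k)|^2}{|k|^2}\,dk\leq Cr^{2-d}.
$$
Take $\alpha=c_0/K^2$, with $c_0>0$ independent of $K$ and so small
that $4\kappa\alpha\|B\|\leq1$. With $\xi$ a standard Gaussian vector,
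$$
\pi_L\bigl(e^{\alpha\|AU\|_2^2/2}\bigr)
={\mathbb E}\,\pi_L\bigl(e^{\sqrt\alpha\langle A^\top\xi,U\rangle}\bigr)
\leq\det({\rm Id}-2\kappa\alpha B)^{-1/2}\leq e^{2\kappa\alpha\Tr B}.
$$
If $r$ is large, it follows that
$\pi_L(\|AU\|_2^2>\eps^2n^d)\leq\exp\{-\alpha\eps^2n^d/4\}$. By
Cauchy--Schwarz, $V_{r,K}>\eps$ implies this event for some $z$. \qed

\subsection{The main lemma for general systems}\label{sec-hard}

A {\em mirror} is a hyperplane $H_t=\{x:x\cdot v=t\}$, where $t\in\Z$
and $v$ is $e_i$ or $e_i+e_j$ with $i\neq j$. Reflection in a mirror
is an automorphism of $\Z^d$ that preserves $\cE$ and $\cO$, and no
edge has its ends strictly on opposite sides. A measure $\nu$ is {\em
reflection positive} in a mirror if it is invariant under the
reflection and $\nu(hh^*)\geq0$ for all real local $h$ supported on
one closed side. Here $h^*$ is the reflection of $h$.

Fix $v$ and let $\Gamma=(2\Z)^d\cap H_0$. Let $\nu$ be a
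$\Gamma$-invariant measure on the slab $H_a\cup\cdots\cup H_b$, under
which almost surely no edge has weight zero. For a large ball $Q$ in
$H_0$, consider the part of the slab that projects orthogonally into
$Q$. Take its entropy plus its expected log-weight, and divide by the
number of vertices in $Q$. Let $F(a,b)$ be the limit as $Q$ grows. The
{\em cost} of the slab is
$$
\Delta(a,b)=(b-a)p-F(a,b)+\tfrac12F(a,a)+\tfrac12F(b,b).
$$

\begin{lemma}\label{lem-glue}
For $a<b$ there is a $\Gamma$-invariant measure $\tilde\nu$ on
$S^{\Z^d}$ that agrees with $\nu$ on the slab, is reflection positive
in $H_a$ and $H_b$ (and hence periodic), and satisfies
$$
F(\tilde\nu)\geq p-\Delta(a,b)/(b-a).
$$
In particular $\Delta(a,b)\geq0$. If $\nu$ is the restriction of a
$2$-periodic equilibrium state and $b-a$ is even, then
$\Delta(a,b)=0$.
\end{lemma}

\pf Reflected copies of the part of the slab over $Q$ cover the
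infinite cylinder over $Q$, with consecutive copies sharing a face.
Form the Markov chain in which each copy has the reflected law $\nu$,
and the two sides of each face are independent given that face. This
measure is reflection positive in every face. By the chain rule, its
entropy plus expected log-weight per copy is that of one copy minus
the mean of that of its two faces. Average over translates by
$\Gamma\cap Q$ and take a weak limit point as $Q$ grows. Reflection
positivity is preserved, and subadditivity of entropy gives the bound
on $F(\tilde\nu)$.

In the last statement, consecutive slabs of width $b-a$ have the same
law. Submodularity of entropy gives
$$
F(a,a+k(b-a))\leq kF(a,b)-(k-1)F(a,a).
$$
Dividing by $k$ and letting $k\rightarrow\infty$ gives
$\Delta(a,b)\leq0$. \qed

\begin{lemma}\label{lem-rp}
Every equilibrium state $\mu$ of a non-degenerate system is
$2$-periodic and is reflection positive in every mirror.
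\end{lemma}

\pf Let $k$ be an even period of $\mu$, and let $h$ be local. Apply
(\ref{variational}) and Lemma \ref{lem-gauss} to
$\Phi=t\sum_x(h_{x+2e_i}-h_x)$, summing over those $x\in(k\Z)^d$ for
which both terms are supported in $[0,L/2]^d$. Letting
$L\rightarrow\infty$ gives $t\mu(h_{2e_i}-h)\leq\kappa t^2$ for all
real $t$. So $\mu(h_{2e_i})=\mu(h)$, and $\mu$ is $2$-periodic.

Now fix a mirror $H_a$, and apply Lemma \ref{lem-glue} to $\mu$ with
$b-a$ even. The resulting $\tilde\mu$ is an equilibrium state, so it
too is $2$-periodic. It therefore agrees with $\mu$ on every finite
set that can be moved into the slab by an element of $(2\Z)^d$. Hence
$\tilde\mu\rightarrow\mu$ as $b\rightarrow\infty$, and $\mu$ is
reflection positive in $H_a$. \qed

In the next lemma it is essential that the constant does not depend on
the system. The proof uses the spectral representations attached to
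coordinate and diagonal mirrors. The idea of combining the two appears
in \cite[Section 5]{ADC}; see also \cite{Qiu}.

\begin{lemma}\label{lem-ergodic}
For $d\geq3$ there is $C=C(d)$ such that every spin system on $\Z^d$
has a $2$-periodic equilibrium state $\nu$ with
\begin{equation}\label{ergodic}
\Var_\nu\Bigl(R^{-d}\sum_{x\in[0,R)^d}\phi(\sigma_{z+2x})\Bigr)\leq CR^{-2/3}
\end{equation}
for all $\phi:S\rightarrow[-1,1]$, $z\in\Z^d$ and $R\geq1$.
\end{lemma}

\pf First let the system be non-degenerate, and let $\nu$ be any pure
phase. Let $\phi_x$ be $\phi(\sigma_{z+2x})$ minus its mean. Let $\fs$
be the spectral measure of this stationary field, so that
$\nu(\phi_0\phi_x)=\int e^{ik\cdot x}\,\fs(dk)$. It has mass at most
$1$, and by ergodicity it has no atom at $0$. For $u\in\R/2\pi\Z$
write $|u|$ for the distance from $u$ to $0$.

Let $v$ be $e_1$ or $e_1+e_2$. Write $k^\perp$ for $(k_2,\ldots,k_d)$
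or $(k_1-k_2,k_3,\ldots,k_d)$ respectively. Given finitely many
complex coefficients $a_x$ with $x\cdot v=0$, put
$$
A_j=\sum_xa_x\phi_{x+jv},\qquad
c_j=\nu(\overline{A_0}A_j)=\int e^{ijk\cdot v}|\hat a(k)|^2\,\fs(dk).
$$
For $t=0,1$, reflection in the mirror $\{y:(y-z)\cdot v=t|v|^2\}$
takes $A_j$ to $A_{t-j}$. By Lemma \ref{lem-rp}, $c_j=c_{-j}$ and the
matrices $(c_{i+j})_{i,j\geq0}$ and $(c_{i+j+1})_{i,j\geq0}$ are
positive semidefinite. So $(c_j)_{j\geq0}$ is a bounded Stieltjes
moment sequence, and $c_j$ is the integral of $\zeta^{|j|}$ against a
positive measure on $[0,1]$. In other words, the image of $|\hat
a|^2\fs$ under $k\mapsto k\cdot v$ is a positive mixture of the point
mass at $0$ and the densities
$$
P_\zeta(u)=\frac1{2\pi}\,\frac{1-\zeta^2}{(1-\zeta)^2+4\zeta\sin^2(u/2)},
\qquad0\leq\zeta<1.
$$
These satisfy $P_\zeta(\pi)\leq P_\zeta(u)\leq\pi^2P_\zeta(\pi)/|u|^2$.
Also $\hat a$ is an arbitrary trigonometric polynomial in $k^\perp$,
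so it can approximate any indicator of $k^\perp$ in $L^2(\fs)$. It
follows that for Borel sets $B$ and $J\subseteq\{|u|\geq b\}$,
\begin{equation}\label{harnack}
\fs(k\cdot v\in J,~k^\perp\in B)\leq
3|J|b^{-2}\,\fs(|k\cdot v|\geq1,~k^\perp\in B).
\end{equation}
The same holds with the coordinates permuted.

Next we claim that for $\eta\leq b/10$,
\begin{equation}\label{thin}
\fs(|k_1|\geq b,~|k_2|\leq\eta,~k_3\in B)\leq
60\eta b^{-2}\,\fs(|k_1-k_2|\geq b/2,~k_3\in B).
\end{equation}
Partition the circle into arcs of length at most $\eta$, and split the
set on the left according to the arc that contains $k_1-k_2$. Each arc
that occurs lies in $\{|u|\geq b-2\eta\}$. It confines $k_1+k_2$ to an
arc of length at most $5\eta$ inside $\{|u|\geq b/2\}$. Applying
(\ref{harnack}) with $v=e_1+e_2$ and summing over the arcs gives
(\ref{thin}).

Let $\eta\leq1/40$, and apply (\ref{thin}) with $b=1$ and
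$B=[-\eta,\eta]$. On the right, one of $|k_1|$ and $|k_2|$ is at least
$1/4$. So we may apply (\ref{thin}) again, to that coordinate and
$k_3$. This gives
$$
\fs(|k_1|\geq1,~|k_2|\leq\eta,~|k_3|\leq\eta)\leq C\eta^2.
$$
Now (\ref{harnack}) with $v=e_1$ gives
$$
\fs(\eta/2<|k_1|\leq\eta,~|k_2|\leq\eta,~|k_3|\leq\eta)\leq C\eta.
$$
Summing over coordinates and dyadic scales, we get
$\fs(\|k\|_\infty\leq\eta)\leq C\eta$. The variance in (\ref{ergodic})
is therefore at most $C\eta+\pi^2/(R\eta)^2$. Take $\eta=R^{-2/3}/40$.

For a general system, choose symmetric invertible matrices
$W_n\rightarrow W$ with positive entries and $W_n\geq W$ entrywise.
Let $\nu$ be a weak limit point of pure phases $\nu_n$ of these
systems. It satisfies (\ref{ergodic}). Fix $\delta>0$. For large $n$,
the free energy of $\nu_n$ computed with the entries $W(a,b)+\delta$
is at least $p$. By upper semicontinuity the same is true of $\nu$.
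Letting $\delta\downarrow0$ gives $F(\nu)\geq p$. \qed

We can now bound the response of the system to a field that depends
only on the last coordinate.

\begin{lemma}\label{lem-layer}
Assume (i). For each $\eps>0$ there are an integer $w$ and constants
$\eta,C>0$ such that the following holds. Let $r$ and $L$ be multiples
of $w$, with $L$ even and large. Let $I_1,\ldots,I_n$ be disjoint arcs
of $\Z_L$, and let $A_i,B_i\subseteq I_i$ be arcs of length $r$. Then
$t=(\eta/r)\sum_i({\bf 1}_{A_i}-{\bf 1}_{B_i})$ satisfies
$$
\log\pi_L\Bigl(\exp\sum_xt(x_d)g_x\Bigr)\leq(\eps\eta n+C)L^{d-1}.
$$
\end{lemma}

\pf We may assume that distinct points of $X$ are more than $2\eps$
apart. Fix $w\geq2/\eps$, and use the mirrors with $v=e_d$. For a
$\Gamma$-invariant measure on layers $j,\ldots,j+w$, let $y_j$ be the
average of the expectations of $g_x$ over $j\leq x_d<j+w$. Call the
measure {\em flat} if in each layer it satisfies (\ref{ergodic}) with
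$d-1$ in place of $d$.

We claim that there is $\Delta_0>0$ such that for every flat measure,
\begin{equation}\label{cost}
\dist(y_j,X)>\eps/2\quad\Longrightarrow\quad\Delta(j,j+w)\geq\Delta_0.
\end{equation}
If not, take a sequence of counterexamples with cost tending to $0$.
We may assume that $j$ is fixed and that $y_j\rightarrow y\notin X$.
The extensions given by Lemma \ref{lem-glue} are $2w$-periodic, and
their free energies tend to $p$. So a weak limit point of them is an
equilibrium state. It is invariant under reflection in $H_j$ and
$H_{j+w}$. It is also flat, because (\ref{ergodic}) is a closed
condition. Thus the spatial average of $f$ in each layer is almost
surely constant, and the average over $\Z^d$ is almost surely $y$.
Averaging over $(2\Z)^d$ and decomposing into pure phases gives $y\in
X$. This contradiction proves (\ref{cost}).

Now regard the configuration on a column $\{x'\}\times\Z_L$ as a
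single spin at $x'\in\Z^{d-1}$, keeping only columns of positive
weight. Absorb the weights within a column, and the field, into the
activities. These depend only on the parity of $x'$. The interaction
$\prod_jW(\xi_j,\xi'_j)$ is symmetric. So we have a spin system in
dimension $d-1\geq3$ with at most $|S|^L$ spins. Let $P$ be its
maximum free energy, and let $\nu$ be the equilibrium state given by
Lemma \ref{lem-ergodic}. Then
$$
P=F_0+\sum_jt(j)\nu(g_{je_d}),
$$
where $F_0$ is the free energy per column of $\nu$ without the field.
The restriction of $\nu$ to every slab is flat.

Cut $\Z_L$ into $L/w$ consecutive slabs. Reveal one boundary layer,
and then the slabs in order. By the chain rule and submodularity,
$$
F_0\leq\log|S|+\sum_j\bigl(F(j,j+w)-F(j,j)\bigr),
$$
where $j$ runs over the boundary layers. Summing over the $w$ ways to
cut gives
$$
\sum_{j\in\Z_L}\Delta(j,j+w)\leq w(Lp-F_0+\log|S|).
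$$
Call $j$ {\em costly} if $\dist(y_j,X)>\eps/2$, and set
$\eta=\Delta_0/(2w)$. By (\ref{cost}), and since all costs are
non-negative, the number $b$ of costly $j$ satisfies
$$
2\eta b\leq Lp-F_0+\log|S|.
$$

We have $|y_{j+1}-y_j|\leq2/w\leq\eps$. So if $I_i$ contains no costly
$j$, then all $y_j$ with $j\in I_i$ are within $\eps/2$ of the same
point of $X$. The averages of $\nu(g_{je_d})$ over $A_i$ and over
$B_i$ are averages of such $y_j$, because $w$ divides $r$. So $I_i$
contributes at most $\eps\eta$ to $\sum_jt(j)\nu(g_{je_d})$. Each
remaining arc contributes at most $2\eta$. Hence
$$
P\leq F_0+\eps\eta n+2\eta b\leq Lp+\log|S|+\eps\eta n.
$$
By Lemma \ref{lem-torus}(a) for the column system, the logarithm of
the total weight on the torus with the field is at most
$(P+d\log|S|)L^{d-1}$. Subtracting the lower bound on $\log Z_L$ from
Lemma \ref{lem-torus}(b) completes the proof. \qed

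\noindent{\em Proof of Lemma \ref{lem-main} under (i): }Take $w$ and
$\eta$ from Lemma \ref{lem-layer}. Choose an even multiple $r$ of $w$
with $\eps\eta r^{d-1}\geq\log2$. Fix $0\leq k<K$ and a coset $\cC$ of
$(r\Z)^{d-1}\times2K\Z$ in the torus, so that
$r^{d-1}|\cC|=L^d/(2K)$. For signs $s_x=\pm1$ consider
$$
\Phi=\eta r^{d-1}\sum_{x\in\cC}s_x(Y^r_{x+ke_d}-Y^r_x)
=\sum_{x'\in\Z_L^{d-1}}\sum_{j\in\Z_L}t_{x'}(j)g_{(x',j)}.
$$
Each $t_{x'}$ has the form in Lemma \ref{lem-layer}, with $n=L/(2K)$.
The inner sum depends only on the columns above $x'+\{0,1\}^{d-1}$.
Apply Lemma \ref{lem-chess} to the column system without a field,
using blocks of side $1$, and then apply Lemma \ref{lem-layer} to each
factor. This gives
$$
\log\pi_L(e^\Phi)\leq\frac{\eps\eta L^d}{2K}+CL^{d-1}.
$$
There are $2^{|\cC|}\leq\exp\{\eps\eta L^d/(2K)\}$ choices of signs.
So Markov's inequality gives
$$
\pi_L\Bigl(\frac1{|\cC|}\sum_{x\in\cC}|Y^r_{x+ke_d}-Y^r_x|>3\eps\Bigr)
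\leq\exp\Bigl\{-\frac{\eps\eta L^d}{2K}+CL^{d-1}\Bigr\}.
$$

The same holds in each direction, and the number of choices of
direction, coset and $k$ does not depend on $L$. So, except with
probability $\exp\{-\eps\eta L^d/(3K)\}$, the average of
$|Y^r_{x+ke_i}-Y^r_x|$ over the torus is at most $3\eps$ for all $i$
and $k$. In that case the average of $|Y^r_{x+z}-Y^r_x|$ is at most
$3d\eps$ for every $z\in[0,K)^d$. The mean of $Y^r_{x+z}$ over these
$z$ equals the mean of $Y^K_{x+u}$ over $u\in[0,r)^d$, which by
(\ref{lipschitz}) is within $2dr/K$ of $Y^K_x$. Thus
$V_{r,K}\leq3d\eps+2dr/K$. Replacing $\eps$ by $\eps/(4d)$ and taking
$K$ large gives the lemma. \qed

\end{document}
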